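\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\N{\mathcal N}
\def\B{\mathcal B}
\def\Q{\mathcal Q}
\def\C{\mathcal C}
\def\E{\mathcal E}
\def\x{\langle x\rangle}
\def\Kl{\underline K}
\def\Kh{\overline K}

\begin{document}

\title[Gravity-capillary waves in 3D]{A short proof of global regularity for gravity-capillary water waves in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deng, Ionescu, Pausader and Pusateri proved that small, smooth, localized data for the three-dimensional gravity-capillary water-wave system give global solutions. We give a self-contained and much shorter proof, which also yields the decay rate $t^{-5/6}$ with no loss.

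The energies are built from time derivatives of the solution and the second variation of the Hamiltonian, without paradifferential calculus. Their resonant cubic increments are bounded by Schur's test and fractional regularity in time, without a curvature condition on the resonant set. The dispersive analysis propagates a weight of order about $1/2$ and does not examine iterated resonances.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Waves on deep water are driven by two restoring forces, gravity and surface tension. If only one of them acts, small waves in three dimensions decay like $t^{-1}$. If both act, the group velocity has a minimum and the decay slows to $t^{-5/6}$, while a hypersurface of three-wave resonances is present. Global regularity in this case was established in \cite{DIPP}. The purpose of this paper is to prove that theorem by simpler means.

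\subsection{The water-wave system}
Let an irrotational perfect fluid fill the region below the graph of $h(t):\R^2\to\R$, and let $\phi$ be the trace of its velocity potential. With $G(h)$ the Dirichlet--Neumann operator, the equations are
\begin{equation}\label{WW}
\partial_th=G(h)\phi,\qquad
\partial_t\phi=-gh+\sigma\,\mathrm{div}\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac{|\nabla\phi|^2}2+\frac{(G(h)\phi+\nabla h\cdot\nabla\phi)^2}{2(1+|\nabla h|^2)}.
\end{equation}
By \cite{Zak,CS} they can be written as $\partial_th=\delta H/\delta\phi$, $\partial_t\phi=-\delta H/\delta h$, where
\[
H=\int_{\R^2}\tfrac12\phi\,G(h)\phi+\tfrac g2h^2+\sigma\big(\sqrt{1+|\nabla h|^2}-1\big)\,dx .
\]

\subsection{The main theorem}
Let $\Omega=x_1\partial_2-x_2\partial_1$ and $U=(g-\sigma\Delta)^{1/2}h+i|\nabla|^{1/2}\phi$. Put $\|U\|_{H^{N',N}_\Omega}=\sum_{j\le N'}\|\Omega^jU\|_{H^N}$.

\begin{theorem}\label{main}
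Let $g,\sigma>0$, and let $N_0,N_1,N_3,N_4$ be positive integers with
\begin{equation}\label{par}
N_0=2N_1+N_3,\qquad N_0,N_3\in3\mathbb Z,\qquad N_1-N_4\ge2000,\qquad N_4\ge N_3/2+50.
\end{equation}
There are $\bar\e,C>0$ such that if
\[
\|U_0\|_{H^{N_0}\cap H_\Omega^{N_1,N_3}}+\sup_{2j+|\alpha|\le N_1+N_4}\|(1+|x|)^{9/10}\partial^\alpha\Omega^jU_0\|_{L^2}=\e_0\le\bar\e,
\]
then \eqref{WW} has a unique global solution with $U\in C([0,\infty);H^{N_0})$ and $U(0)=U_0$. For all $t\ge0$,
\[
(1+t)^{-C\e_0}\|U(t)\|_{H^{N_0}\cap H_\Omega^{N_1,N_3}}+(1+t)^{5/6}\|U(t)\|_{L^\infty}\le C\e_0 .
\]
\end{theorem}

\begin{remark}
This contains \cite[Theorem 1.1]{DIPP}, which assumes the weight $(1+|x|)^{1-50\delta}$ for small $\delta$ and gives growth $t^{\delta^2}$ and decay $t^{-5/6+3\delta^2}$. The solution class is the same, written in terms of $U$. The parameters in \cite{DIPP} are arranged so that $N_0=2N_1+N_3$ and $N_1-N_4=1/\delta$, and the values given there ($\delta=1/2000$, $N_0=4170$, $N_1=2070$, $N_3=30$, $N_4=70$) satisfy \eqref{par}. Divisibility by $3$ is implicit in \cite{DIPP}, whose energy is made of integer powers of an operator of order $3/2$. We do not recover the finer $Z$-norm information in \cite[Remark 1.2]{DIPP}.
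\end{remark}

\subsection{Background}
For the local theory see \cite{Wu99,Lan,ABZ} and the references there. In three dimensions, global solutions were constructed for gravity waves by Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu11}, and for capillary waves in \cite{GMSc}. Ifrim--Pineau--Tataru \cite{IPT} have recently removed the localization assumption for gravity waves, which have no nontrivial three-wave resonances. For gravity-capillary waves on the torus, Feola--Montalto--Murgante \cite{FMM} obtain a quadratic lifespan for almost every $\sigma$.

We know of no proof of global regularity for \eqref{WW} other than that of \cite{DIPP}. Its energy estimates use a paralinearization of $G(h)$, a corrected good unknown, and a $TT^*$ bound whose nondegeneracy hypothesis is checked partly by computer. Its dispersive estimates use an atomic norm with almost a full weight, together with algebraic properties of iterated resonances. None of these appears below.

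\subsection{Main ideas}
\subsubsection{Energy estimates}
We differentiate the equation only by $\partial_t$ and $\Omega$, which we count as $3/2$ and $2$ derivatives. The second variation of $H$ gives an exact energy identity. It loses no derivatives, and its cubic terms gain half a derivative.

The cubic terms contain a low-order factor of size $T^{-5/6}$ at times $t\approx T$. We cut this factor into pieces of size $A/T$, where $1\le A\le T^{1/6}$. H\"older's inequality loses a factor $A$ on such a piece. If the other two factors were free waves, Schur's test would instead gain a factor $A^{-1}$. Interpolating, we need only $2/5$ of a time derivative on the profiles of those two factors. The same estimate, inserted in the equation, supplies $3/5$ of a time derivative. At frequency $L$ this works on intervals of length $TL^{-7/5}$. Each interval contributes $L^{-3/2}$, so the contributions can be summed.

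\subsubsection{Dispersive analysis}
With angular regularity, a weight $|x|^{1/2}$ gives the sharp decay away from the origin. At this level cubic terms are handled by H\"older's inequality. For the quadratic terms we bootstrap the Fourier transform in time of the derivative of the profile. This lets us write the solution as a superposition of modulated free waves, and Schur's test applies again. Focusing at the origin is controlled by a separate pointwise bound on the increments.

\subsubsection{Sources}
From \cite{DIPP} we take the variable $U$, the use of many rotations, the special frequencies $\gamma_0,\gamma_1$, Schur's test on sublevel sets of the phase, angular integration by parts, and approximate finite speed of propagation. We prove what we need of these. Normal forms are due to Shatah \cite{Sha}, and the method of space-time resonances to Germain--Masmoudi--Shatah \cite{GMS}. Time derivatives were used in energy estimates for capillary waves by Rousset--Tzvetkov \cite{RT}. Our time-regularity norms are those of Bourgain \cite{Bou}, on frequency-dependent intervals as in \cite{KT,IKT}; they were combined with angular regularity for quadratic Schr\"odinger equations in \cite{HKO}. The flattening in Appendix \ref{appA} is the regularizing one of \cite{Lan}, used to prove analyticity of $G(h)$ in \cite{BMV}.

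\subsection{Organization}
Section \ref{s2} reduces the theorem to two propositions, and Section \ref{s3} collects consequences of their hypotheses. The energy estimate is proved in Sections \ref{s4}--\ref{s5}, and the dispersive estimate in Section \ref{s7}. Sections \ref{s6} and \ref{s8} and Appendix \ref{appA} treat the linear flow, the phases and the Hamiltonian. They do not depend on the bootstrap and are used throughout. Appendix \ref{appB} removes a frequency truncation.

\section{The main propositions}\label{s2}

\subsection{Definitions and notation}
By scaling we take $g=\sigma=1$. From now on
\[
\delta=1/2000,\qquad q=100,\qquad M=N_1+N_4-10,
\]
so that $N_0/2+40\le M\le2N_1-2010$. Let $\lambda(r)=\sqrt{r+r^3}$ and $\Lambda=\lambda(|D|)$. Then $\lambda'\ge0.9$ and $\lambda'(r)\approx r^{1/2}+r^{-1/2}$. The function $\lambda''=(3r^4+6r^2-1)/(4\lambda^3)$ has one zero, which is simple, at $\gamma_0=0.393\ldots$. Put $\gamma_1=\sqrt2$.

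Fix an even bump function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_K$, $K\in2^{\mathbb Z}$, be Littlewood--Paley projections. Let $\varphi_R(x)$, $R=1,2,4,\dots$, be a radial dyadic partition of unity. Put
\[
\chi_1(\xi)=\chi(20(|\xi|-\gamma_1)),\quad\tilde\chi_1(\xi)=\chi(10(|\xi|-\gamma_1)),\quad\Pi_y=\chi(|D|/y)\chi(i\Omega/y^2),
\]
\[
\|u\|_{p;m}=\sum_{|\alpha|+2j\le m}\|\partial^\alpha\Omega^ju\|_{L^p},\qquad\|u\|_E=\sum_{j\le N_1}\|\Omega^ju\|_{H^{N_0-2j}}.
\]
Since $|D|$ and $\Omega$ commute, $\|\cdot\|_E$ is equivalent to the norm of $H^{N_0}\cap H_\Omega^{N_1,N_3}$. Sobolev's inequality in polar coordinates gives, for $p\in\{2,4\}$,
\begin{equation}\label{sob}
|u(x)|\lesssim\x^{-1/p}\|u\|_{p;3},\qquad\quad\rho\int_{\mathbb S^1}|\hat u(\rho\theta)|^2d\theta\lesssim R\|u\|_2^2\ \text{ if }\operatorname{supp}u\subset\{|x|\le R\}.
\end{equation}

We use the following case of the $A_p$ theory \cite[Chapter V]{St}. If $1<p<\infty$ and $-2/p<a<2/p'$, then the maximal operator $\mathcal M$ and the Riesz transforms are bounded in the norm $\|\x^a\cdot\|_p$. This holds on $\R^2_x$ and on $\R^2_x\times\R_z$. Also, $\mathcal M$ is bounded in $\|\x^a\cdot\|_\infty$ for $0\le a<2$.

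\subsubsection{The equation}
With $\langle U,V\rangle=\Re\int U\overline V$, the system \eqref{WW} reads
\begin{equation}\label{eq}
\partial_tU=-i\Lambda\nabla H(U)=-i\Lambda U+\N,\qquad H=\tfrac12\|U\|_2^2+\sum_{k\ge3}H_k(U,\dots,U).
\end{equation}
The forms $H_k$ are symmetric and real multilinear. They are invariant under translations and rotations, so $\partial_j$ and $\Omega$ obey the Leibniz rule. We have $\N=\sum_{k\ge2}\N_k(U,\dots,U)$, where
\[
\langle\N_k(U_1,\dots,U_k),V\rangle=(k+1)H_{k+1}(U_1,\dots,U_k,i\Lambda V).
\]

The cubic part is $H_3(U,U,U)=\frac12\int h(|\nabla\phi|^2-(|D|\phi)^2)$. Split its arguments into $U$ and $\overline U$, and into dyadic pieces. We obtain multipliers on $\xi_1+\xi_2+\xi_3=0$, $|\xi_i|\approx K_i$, each with a phase $\Phi=\pm\Lambda(\xi_1)\pm\Lambda(\xi_2)\pm\Lambda(\xi_3)$. Let $\Kl$ and $\Kh$ be the smallest and largest $K_i$.

We say that a symbol has \emph{size} $\mathfrak s$ if, as a function of the smallest frequency and one other, its derivatives of order $(\alpha,\beta)$ are $O(\mathfrak s\Kl^{-|\alpha|}\Kh^{-|\beta|})$. The corresponding form is then bounded by $C\mathfrak s\int\prod\mathcal Mu_i$. It also obeys H\"older's inequality for all exponents in $[1,\infty]$.

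If $\xi_1$ is the frequency of $h$, the symbol of $H_3$ is a multiple of
\[
\frac{|\xi_2||\xi_3|+\xi_2\cdot\xi_3}{\langle\xi_1\rangle|\xi_2|^{1/2}|\xi_3|^{1/2}}=\frac{|\xi_1|^2-(|\xi_2|-|\xi_3|)^2}{2\langle\xi_1\rangle|\xi_2|^{1/2}|\xi_3|^{1/2}}.
\]
Using the second expression when $\xi_1$ is the smallest frequency, we see that each piece has size
\begin{equation}\label{size}
(\Kl\Kh)^{1/2}\langle\Kh\rangle^{-1}.
\end{equation}
The pieces of $\N_2$ carry an extra factor $\lambda(K_{\rm out})$, where $K_{\rm out}$ is the output frequency.

\subsubsection{The profile}
By Lemma \ref{geo}(i), $1/\Phi$ has size $\Kl^{-1/2}$ when $\Kl\Kh\le c_0$. Let $\Q$ be the sum of the pieces of $\N_2$ with $\Kl\Kh>c_0$. Let $\B$ be the sum of the other pieces, with symbols multiplied by $i/\Phi$, where $\Phi$ contains the output frequency with a plus sign. Put
\[
\tilde U=U+\B(U,U),\qquad f=e^{it\Lambda}\tilde U .
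\]
Then
\begin{equation}\label{nf}
(\partial_t+i\Lambda)\tilde U=\Q(U,U)+2\B(\N,U)+\sum_{k\ge3}\N_k .
\end{equation}
By \eqref{size}, $\Q$ and $\B$ obey H\"older's inequality, with the weights allowed above and a loss of three derivatives. For $\B$ we need in addition that the norms of $P_Ku$, $K\le1$, be summable for each input $u$.

\subsection{The bootstrap}
Fix $\kappa\ge1$. Apply $P_{\le\kappa}$ to $U_0$ and to every argument of $H_k$, $k\ge3$. The truncated system has the same form \eqref{eq} and the same symmetries. All our estimates are uniform in $\kappa$, so we omit it from the notation.

By Lemmas \ref{multi} and \ref{lin}(v), the truncated system is solved locally by iteration for small data. The iteration space consists of the functions with spectrum in $\{|\xi|\le2\kappa\}$ and $\|U\|_E+\|\x^{0.52}U\|_{2;M}<\infty$. Assume that, on $[0,T_*]$,
\begin{gather}
\|U(t)\|_E\le\e_1\langle t\rangle^\delta,\label{B1}\\
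\|U\|_{2;M}+\langle t\rangle^{5/6}\|U\|_{\infty;M-15}+\sum_{a\in\{0,\,0.36\}}\langle t\rangle^{0.489-a}\|\x^aU\|_{4;M-15}\le\e_1,\label{B2}\\
\|\x^{0.49}f\|_{2;M}+\|\x^{0.52}(1-\chi_1(D))f\|_{2;M}\le\e_1,\label{B3}\\
\Big\|\int_Ie^{it\omega}\partial_tf\,dt\Big\|_{2;M}\le\e_1T^{-0.497}.\label{B4}
\end{gather}
Here $\e_0\le\e_1\ll1$. The bound \eqref{B4} is assumed for all $T\ge1$, all intervals $I\subset[T,2T]\cap[0,T_*]$, and all $|\omega|\le T^{-\delta}$.

\begin{proposition}[Energy bound]\label{Pen}
Under \eqref{B1}--\eqref{B4}, $\|U(t)\|_E\lesssim\e_0\langle t\rangle^{C\e_1}$ on $[0,T_*]$.
\end{proposition}

\begin{proposition}[Dispersive bounds]\label{Pdisp}
Under \eqref{B1}--\eqref{B4}, the bounds \eqref{B2}--\eqref{B4} hold with $C(\e_0+\e_1^2)$ in place of $\e_1$.
\end{proposition}

The bootstrap quantities are continuous in $T_*$ and are $O(\e_0)$ at $T_*=0$. By \eqref{B1} and \eqref{dec2} below, they keep the norm of the iteration space finite. Take $\e_1$ to be a large multiple of $\e_0$. A continuity argument then gives global truncated solutions satisfying the bounds of Theorem \ref{main}, uniformly in $\kappa$. Appendix \ref{appB} passes to the limit and completes the proof.

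\section{Consequences of the bootstrap assumptions}\label{s3}

The following lemma is proved in Appendix \ref{appA}. Write $[u]_{p,a}=\|\x^au\|_{W^{5,p}}$ and $[u]_p=[u]_{p,0}$.

\begin{lemma}\label{multi}
(i) For $k\ge3$, $|H_k(U_1,\dots,U_k)|\le C^k\|U_1\|_2\|U_2\|_2\prod_{i\ge3}\|U_i\|_{W^{2,q}}$.

(ii) Let $0\le a<1/2$ and $\N_k=\N_k(U_1,\dots,U_k)$. Then
\[
\|\N_k\|_q\le C^k\prod_i[U_i]_q,\qquad\|\x^{2a}\N_k\|_2\le C^k[U_1]_{4,a}[U_2]_{4,a}\prod_{i\ge3}[U_i]_q\qquad(k\ge2),
\]
\[
\|\x^a\N_k\|_{4/3}\le C^k[U_1]_{4,a}[U_2]_4[U_3]_4\prod_{i\ge4}[U_i]_q\qquad(k\ge3).
\]
For $K\le1$, $P_K\N_k$ obeys the same bounds with an extra factor $K^{1/q}$.
\end{lemma}

In this section $t\in[T,2T]\cap[0,T_*]$ with $T\ge1$. Lemmas \ref{decay} and \ref{timeder} also hold for $t\le1$, with $T=1$.

\begin{lemma}\label{decay}
Let $0\le a\le0.35$ and $0\le s\le0.52$. Put $V=\Pi_{T^\delta}\tilde U$. For $u\in\{U,V\}$,
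\begin{equation}\label{dec1}
\begin{gathered}
\|\x^au\|_{4;M+10}\lesssim\e_1T^{a-0.48},\qquad\|u\|_{q;M+10}\lesssim\e_1T^{-0.8},\\
\|\x^su\|_{\infty;M+7}\lesssim\e_1T^{s-0.73}.
\end{gathered}
\end{equation}
For $u\in\{\N,\B(U,U),\Q(V,V)\}$,
\begin{equation}\label{dec2}
\|\x^{2a}u\|_{2;M+5}\lesssim\e_1^2T^{2a-0.96},\qquad\|u\|_{q;M+5}\lesssim\e_1^2T^{-1.6}.
\end{equation}
Moreover $(\partial_t+i\Lambda)\tilde U=\Q(V,V)+\C$, where
\begin{equation}\label{dec3}
\|\x^a\C\|_{4/3;M+2}\lesssim\e_1^2T^{a-1.44},\qquad\|\x^s\C\|_{2;M+2}\lesssim\e_1^2T^{s-1.69}.
\end{equation}
\end{lemma}

\begin{proof}
For $p\ge2$, the splitting $u=\Pi_yu+(1-\Pi_y)u$ gives
\[
\|u\|_{p;M+10}\lesssim y^{26}\|u\|_{p;M-15}+y^{-1998}\|u\|_{2;2N_1}.
\]
Hence $\|u\|_{p;M+10}\lesssim\|u\|_{p;M-15}^{0.987}\|u\|_E^{0.013}$. By \eqref{B2}, $\|U\|_{q;M-15}\lesssim\e_1T^{-0.819}$, which gives the $L^q$ bound for $U$. With $p=4$ and $u=\varphi_RU$ we get
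\[
\|\varphi_RU\|_{4;M+10}\lesssim\e_1T^{-0.482}\min(1,T/R)^{0.355}.
\]
This gives the $L^4$ bound with some room. The $L^\infty$ bound follows for $s=0.52$ from \eqref{sob} with $a=0.27$, for $s=0$ from the $L^q$ bound, and in between by interpolation.

For $K\le1$ we may use the room to interpolate with $\|P_Ku\|_4\lesssim K^{1/2}\|u\|_2$. Thus $P_KU$ gains a small power of $K$ in the $L^4$ and $L^\infty$ bounds, as required for inputs of $\B$.

Now \eqref{dec2} for $\N$ and $\B(U,U)$ follows from Lemma \ref{multi}(ii) and H\"older's inequality. Extra derivatives of $\Pi_{T^\delta}\B(U,U)$ cost only $T^{O(\delta)}$. So $V$ satisfies \eqref{dec1}, and $\Q(V,V)$ satisfies \eqref{dec2}.

By \eqref{nf}, $\C=\Q(U-V,U+V)+2\B(\N,U)+\sum_{k\ge3}\N_k$. The last sum is bounded by Lemma \ref{multi}(ii). By \eqref{B1}, $\|(1-\Pi_{T^\delta})U\|_{2;M+5}\lesssim\e_1T^{-1}$. So $U-V$ and $\N$ are both $O(\e_1T^{-0.96})$ in $\|\cdot\|_{2;M+5}$. Placing the other factor in weighted $L^4$ or weighted $L^\infty$ gives \eqref{dec3}.
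\end{proof}

For $Z=\partial_t^n\Omega^j$ put $|Z|=3n/2+2j$. We call $Z$ \emph{admissible} if $j\le N_1$ and $|Z|\le N_0$. Let $D_Z=ZU-(-i\Lambda)^n\Omega^jU$.

\begin{lemma}\label{timeder}
We have $\E:=\sum_{Z\text{ admissible}}\|ZU\|_2\approx\|U\|_E$. If $|Z|\le N_0/2+1$, then
\[
\|ZU\|_{W^{2,q}}\lesssim\e_1T^{-0.8},\qquad\|D_Z\|_{W^{16,q}}\lesssim\e_1^2T^{-1.6}.
\]
\end{lemma}

\begin{proof}
Let $s\ge0$ be a multiple of $1/2$ and $j\le N_1$. We prove the following by induction on $n$.
\begin{itemize}
\item[(a)] If $|Z|+s\le N_0$, then $\|D_Z\|_{H^s}\lesssim\e_1T^{-0.8}\|U\|_E$. If $|Z|+s\le M$, the same holds with $\|U\|_{2;M}$ in place of $\|U\|_E$.
\item[(b)] If $|Z|+s\le M-3$, then $\|ZU\|_{W^{s,q}}\lesssim\e_1T^{-0.8}$.
\end{itemize}
Claim (b) follows from (a), \eqref{dec1} and Sobolev's inequality.

For (a), note that $D_{\partial_tZ}=-i\Lambda D_Z+Z\N$. Lemma \ref{multi}(i), the Leibniz rule and interpolation give
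\[
\|\N_k(U_1,\dots,U_k)\|_{H^{\theta-3/2}}\le C^k\|U_1\|_{H^\theta}\prod_{i\ge2}\|U_i\|_{W^{3,q}},\qquad0\le\theta\le1.
\]
Write $s+3/2=m+\theta$ with $m\in\mathbb Z$ and $\theta\in\{0,1/2\}$. Distribute $Z$ and up to $m$ space derivatives over the factors of $\N$. Put the factor of highest order in $H^\theta$, using (a). The others have order at most $N_0/2$, and (b) applies to them. This proves (a).

Since $2N_0/3$ and $2N_3/3$ are integers, $\sum_Z\|\Lambda^n\Omega^jU\|_2\approx\|U\|_E$. So (a) gives $\E\approx\|U\|_E$. The last bound follows from $D_Z=\sum_{l<n}(-i\Lambda)^{n-1-l}\partial_t^l\Omega^j\N$, (b), and the $L^q$ bound in Lemma \ref{multi}(ii).
\end{proof}

\begin{lemma}\label{split}
Let $I=[t_0,t_1]\subset[T,2T]\cap[0,T_*]$ and $T^{-1/5}\le\mu\le T^{-\delta}$. On $I$,
\[
f(t)=f^\flat+\int e^{it\omega}f^\sharp(d\omega)+f^{\rm hi}(t),
\]
where the three terms have the following properties.

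(i) $f^\flat=\sum_{R\le T^{0.98}}(f_R'+f_R'')$, with $f_R'=\varphi_R(1-\chi_1(D))f(t_0)$ and $f_R''=\tilde\chi_1(D)\varphi_R\chi_1(D)f(t_0)$. We have $\|f_R'\|_{2;M}\lesssim\e_1R^{-0.52}$ and $\|f_R''\|_{2;M}\lesssim\e_1R^{-0.49}$.

(ii) The measure $f^\sharp$ is supported in $|\omega|\le\mu$. Its total variation in $\|\cdot\|_{2;M}$ is $O(\e_1T^{-0.48})$.

(iii) $\|f^{\rm hi}\|_{2;M}\lesssim\e_1\mu^{-1}T^{-0.96}$ and $\|e^{-it\Lambda}f^{\rm hi}\|_{\infty;M-5}\lesssim\e_1\mu^{-2}T^{-1.6}$.
\end{lemma}

\begin{proof}
By \eqref{B3}, (i) holds and $\|f(t_0)-f^\flat\|_{2;M}\lesssim\e_1T^{-0.48}$. We put this difference into $f^\sharp$, at $\omega=0$.

Extend $f$ by constants outside $I$, and let $F(t)=\chi(t/3T)(f(t)-f(t_0))$. Then $\partial_tF$ equals $1_I\partial_tf$ plus a term which is supported in $|t|\ge3T$ and has norm $O(\e_1T^{-1.497})$. By \eqref{B4}, the Fourier transform in time satisfies
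\[
\|\hat F(\omega)\|_{2;M}\lesssim\e_1T^{-0.497}\min(T,|\omega|^{-1}),\qquad|\omega|\le\mu.
\]
We add a constant multiple of $\chi(2\omega/\mu)\hat F(\omega)\,d\omega$ to $f^\sharp$, and (ii) follows.

The remainder is $f^{\rm hi}=k*\partial_tF$, where $|k(s)|\lesssim_n\langle\mu s\rangle^{-n}$ for all $n$. Now (iii) follows from \eqref{dec2}--\eqref{dec3} and the bound $\|e^{is\Lambda}P_K\|_{L^\infty\to L^\infty}\lesssim1+|s|\lambda(K)$. The latter comes from rescaling $\|\check m\|_1^2\lesssim\|m\|_2\|\nabla^2m\|_2$.
\end{proof}

\section{Energy estimates, I: setup and the main trilinear lemma}\label{s4}

\subsection{The energy identity}
Let $Z\ne1$ be admissible and $W=ZU$. Write $Z\nabla H(U)=H''(U)W+F_Z$, and define
\[
E_Z=\tfrac12\langle H''(U)W,W\rangle+\langle F_Z,W\rangle .
\]
We have $\partial_tW=-i\Lambda(H''W+F_Z)$, and $i\Lambda$ is skew. Hence $\langle H''W+F_Z,\partial_tW\rangle=0$, and
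\begin{equation}\label{id}
\frac d{dt}E_Z=\tfrac12\langle(\partial_tH'')W,W\rangle+\langle\partial_tF_Z,W\rangle .
\end{equation}

The right side is a sum of terms $H_k(W,Z_1U,\dots,Z_{k-1}U)$, where $Z_1\cdots Z_{k-1}=\partial_tZ$ and at least two $Z_i$ differ from $1$. Any $Z_i\ne1$ has $|Z_i|\ge3/2$. So every $Z_i$ is admissible, and all but one have $|Z_i|\le N_0/2+1$. The number of terms of degree $k$ is polynomial in $k$.

Let $E_{\rm tot}=H+\sum_{Z\ne1}E_Z$. Lemmas \ref{multi}(i) and \ref{timeder} give $E_{\rm tot}\approx\E^2$ and
\begin{equation}\label{dE}
\frac d{dt}E_{\rm tot}=\sum c\,H_3(G,Z'U,ZU)+O(\e_1^2\langle t\rangle^{-1.6}\E^2).
\end{equation}
The sum is finite, $Z$ and $Z'$ are admissible, and $G$ denotes a function $Z''U$ with $|Z''|\le N_0/2+1$. For the same reasons,
\begin{equation}\label{dW}
(\partial_t+i\Lambda)ZU=\sum c\,\N_2(G,Z'U)+O_{H^{-3/2}}(\e_1^2\langle t\rangle^{-1.6}\E).
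\end{equation}

\subsection{The trilinear lemma}
Let $S_1=P_{\le1}$, and $S_L=P_L$ for dyadic $L>1$. For an interval $J$, let $H^b(J)$ be the Sobolev norm in time of an $L^2(\R^2)$-valued function, computed after rescaling $J$ to $[0,1]$. We use these standard facts.
\begin{itemize}
\item Restriction to a subinterval is uniformly bounded in $H^{3/5}$.
\item Multiplication by the indicator of an interval is uniformly bounded in $H^{2/5}$.
\item Restriction to one of $n$ equal subintervals costs at most $Cn^{1/2}$ in $H^{2/5}$.
\item Integration maps the dual of $H^{2/5}$ to $H^{3/5}$, that is,
\end{itemize}
\begin{equation}\label{dual}
\|w\|_{H^{3/5}(J)}\lesssim\sup_J\|w\|_2+\sup_{\|v\|_{H^{2/5}(J)}\le1}\Big|\int_J\langle\partial_tw,v\rangle dt\Big|.
\end{equation}

Fix $T\ge1$ with $2T\le T_*$. We say that $J\subset[T,2T]$ is an \emph{$L$-interval} if $\frac12TL^{-7/5}\le|J|\le TL^{-7/5}$.

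\begin{lemma}\label{tri}
Let $w_1,w_2$ have the frequency supports of $S_{L_1},S_{L_2}$. Put $L=\max(L_1,L_2)$ and $L'=\min(L_1,L_2)$. For every $L$-interval $J$,
\[
\Big|\int_JH_3(G,e^{-it\Lambda}w_1,e^{-it\Lambda}w_2)\,dt\Big|\lesssim\e_1L^{-3/2}(L'/L)^3\|w_1\|_{H^{2/5}(J)}\|w_2\|_{H^{2/5}(J)} .
\]
If $L\ge T^{1/2}$, the norms $H^{2/5}(J)$ may be replaced by $H^0(J)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Pen}]
Let $\E_T=\sup_{[T,2T]}\E$. Let $X$ be the supremum of $\|e^{it\Lambda}S_LZU\|_{H^{3/5}(J)}$ over admissible $Z$, $L\le T$, and $L$-intervals $J$. It is finite for the truncated system.

We estimate $X$ by \eqref{dual} and \eqref{dW}. The remainder in \eqref{dW} contributes $\e_1^2|J|L^{3/2}T^{-1.6}\E_T\lesssim\E_T$. The quadratic terms give multiples of
\[
\sum_{L_1}\int_JH_3\big(G,S_{L_1}Z'U,i\Lambda e^{-it\Lambda}S_Lv\big)dt,
\]
in which $\Lambda$ costs $L^{3/2}$. For $L_1\le L$, Lemma \ref{tri} bounds the summand by $C\e_1(L_1/L)^3X$.

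For $L_1>L$ we cut $J$ into $n\approx(L_1/L)^{7/5}$ equal $L_1$-intervals. We obtain the bound $C\e_1n^{3/2}(L/L_1)^3(X+\E_T)$, using the last sentence of the lemma if $L_1>T$. Both bounds are summable in $L_1$. Thus $X\lesssim\E_T+\e_1X$, and so $X\lesssim\E_T$.

Next decompose the last two factors in \eqref{dE} dyadically, and cut $[T,2T]$ into $O(L^{7/5})$ $L$-intervals. By Lemma \ref{tri},
\[
|E_{\rm tot}(2T)-E_{\rm tot}(T)|\lesssim\e_1\E_T^2\Big(1+\sum_{L'\le L}L^{7/5-3/2}(L'/L)^3\Big)\lesssim\e_1\E_T^2 .
\]
So $E^*(t)=\sup_{[0,t]}E_{\rm tot}$ satisfies $E^*(t)\le(1+C\e_1)E^*(t/2)$ for $t\ge2$. Gronwall's inequality and Lemma \ref{multi}(i) give $E^*(\min(2,T_*))\lesssim\e_0^2$. Iteration proves the proposition.
\end{proof}

\section{Energy estimates, II: proof of Lemma \ref{tri}}\label{s5}

For bounded $T$, H\"older's inequality suffices, so we take $T$ large.

\subsection{Decomposition of the low-order factor}
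By Lemma \ref{timeder} and \eqref{dec2}, $G=(-i\Lambda)^n\Omega^j\tilde U+O(\e_1^2T^{-1.6})$ in $W^{15,\infty}$. Also $\|P_KG\|_\infty\lesssim\e_1\langle K\rangle^{-15}T^{-5/6}$ by \eqref{B2}.

Apply Lemma \ref{split} with $I=[T,2T]$ and $\mu=T^{-1/5}$. This writes $P_KG$ as a sum of pieces $G_A$, with $1\le A\le T^{1/6}$ and
\begin{equation}\label{GA}
\|G_A(t)\|_\infty\lesssim\e_1\langle K\rangle^{-15}A/T .
\end{equation}
The pieces are of four types.
\begin{itemize}
\item[(0)] $A=1$: the $O(T^{-1.6})$ error, the contribution of $f^{\rm hi}$, and that of $\sum_Rf_R'$ away from $|\xi|=\gamma_0$.
\item[(1)] $A=2^{l/2}$: the contribution of $\sum_Rf'_R$ in the shell $||\xi|-\gamma_0|\approx2^{-l}$, for $2^l\le T^{1/3}$. The last shell is $||\xi|-\gamma_0|\lesssim T^{-1/3}$.
\item[(2)] $A=R^{1/6}$: the contribution of $f_R''$.
\item[(3)] $A=T^{1/6}$: the contribution of $f^\sharp$.
\end{itemize}
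For types (0)--(2), \eqref{GA} follows from Lemma \ref{split} and Lemma \ref{lin}(i), because $\sum_RR^{1/2-0.52}<\infty$ and $R^{1/2-0.49}\le R^{1/6}$. For type (3) it follows by subtraction. At least $24$ unused derivatives are available throughout, beyond the factor $\langle K\rangle^{-15}$.

For a free wave $e^{-it\Lambda}u$, let $F(\rho)=\sup_{|\xi|=\rho}|\hat u(\xi)|$. Sobolev's inequality on the circle bounds $\|F\|_{L^2(\R^2)}$ by $\|u\|_{2;2}$. Pieces of types (1) and (2) are free waves. By \eqref{sob},
\[
\|F\|_1\lesssim\e_12^{-l},\quad\|F\|_\infty\lesssim\e_1\quad\text{in type (1)};\qquad\|F\|_1\lesssim\e_1R^{-0.49},\quad\|F\|_\infty\lesssim\e_1R^{0.01}\quad\text{in type (2)}.
\]
In both cases
\begin{equation}\label{F12}
\|F\|_1\lesssim\e_1A^{-2},\qquad(\|F\|_1\|F\|_\infty)^{1/2}\lesssim\e_1A^{-1}.
\end{equation}
The piece of type (3) is a superposition of free waves multiplied by $e^{it\omega}$, $|\omega|\le T^{-1/5}$. Their norms $\|F\|_2$ have total mass $O(\e_1\langle K\rangle^{-15}T^{-0.48})$.

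\subsection{Interpolation}
Normalize the norms of $w_1,w_2$ to be $1$. Consider one dyadic piece of $H_3$, in which $G$ has frequency $K$. By \eqref{size}, its size is at most a constant times
\[
\mathfrak s=\min(1,\Kl)^{1/2}\langle K\rangle^{1/2}L^{-1/2}.
\]
If $L'\ll L$ then $K\approx L$, so the factor $(L'/L)^3$ will come from decay in $K$.

The pieces with $\Kl\le T^{-0.35}$ are bounded by H\"older's inequality, since $\Kl^{1/2}T^{-5/6}$ sums to $O(T^{-1})$ over them. Assume $\Kl>T^{-0.35}$, and put $y=AL^{-2/5}$. We show that $G_A$ contributes at most
\begin{equation}\label{goal}
C\e_1\mathfrak s\langle K\rangle^{-9}L^{-1}\min(y,y^{-1/5}).
\end{equation}
Within each type $A$ runs over a geometric progression, so this can be summed over $A$ and over the dyadic frequencies, and it proves the lemma.

H\"older's inequality, \eqref{GA} and $|J|A/T\le L^{-1}y$ give the bound with $y$. This uses only the $H^0(J)$ norms. It settles the case $y\le1$, which always holds if $L\ge T^{1/2}$.

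Let $y>1$, so that $L\le T^{5/12}$ and $|J|\gtrsim T^{5/12}$. Put $k=y^3$ and rescale $J$ to $[0,1]$. Let $w_i^{\rm lo}$ be the convolution of $1_{[2/k,1-2/k]}w_i$ with a smooth mollifier supported in $[-1/k,1/k]$. Then $w_i^{\rm lo}$ is supported in $J$, and
\[
\|w_i-w_i^{\rm lo}\|_{H^0(J)}\lesssim k^{-2/5},\qquad\int\|\widehat{w_i^{\rm lo}}(\omega)\|_2\,d\omega\lesssim k^{1/10}.
\]
The terms containing $w_i-w_i^{\rm lo}$ are bounded by H\"older's inequality as before. This gives the factor $yk^{-2/5}=y^{-1/5}$.

In the remaining term we insert a smooth time cutoff adapted to $J$, and expand $w_1^{\rm lo},w_2^{\rm lo}$ by Fourier inversion in time. Up to a negligible error, their time frequencies in the original variable are at most $T^\delta k/|J|\lesssim T^{\delta-5/12}$. The time integral then produces a kernel bounded, for every $n$, by
\[
C_n|J|\big\langle|J|(\Phi+\omega)\big\rangle^{-n}\lesssim\sum_{\epsilon}(|J|\epsilon)^{-1}\,\epsilon^{-1}1_{\{|\Phi+\omega|\le\epsilon\}}+T^{-10}.
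\]
Here $|\omega|\le2T^{-1/5}$, and the sum is over dyadic $\epsilon\in[|J|^{-1},T^{-1/5}]$. Since $T^{-1/5}\ll\Kl^{1/2}$, Lemma \ref{schur} applies.

For type (3), part (a) of that lemma gives the operator bound
\[
\e_1\langle K\rangle^{-9}L^{-1/2}T^{-0.23}\le\e_1\langle K\rangle^{-9}L^{-1/2}A^{-4/3}.
\]
For types (1) and (2), part (b) and \eqref{F12} give $\e_1L^{-1/2}A^{-2}$ for large $L$, and $\e_1A^{-1}$ for bounded $L$. Now $L^{1/2}A^{-4/3}\le y^{-4/3}$, so in every case the bound is $O(\e_1\langle K\rangle^{-9}L^{-1}y^{-1})$. The two Fourier integrals cost $k^{1/5}=y^{3/5}$. This proves \eqref{goal}. \qed

\section{Dispersive analysis, I: linear estimates}\label{s6}

\begin{lemma}\label{lin}
Let $t\ge2$. Let $P$ be either $P_K$ with a fixed neighborhood of $|\xi|=\gamma_0$ smoothly removed, in which case $l=0$, or a smooth projection to $||\xi|-\gamma_0|\approx2^{-l}$ with $2^l\le t^{1/3}$, in which case $K=1$. The last shell is $||\xi|-\gamma_0|\lesssim t^{-1/3}$.

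(i) If $u$ is supported in $|x|\le R\le t/10$, with $R\ge1$, then
\[
\|e^{-it\Lambda}Pu\|_\infty\lesssim K^{3/4}2^{l/2}t^{-1}\|\x^{-1/2}u\|_{1;10}\lesssim K^{3/4}2^{l/2}t^{-1}R^{1/2}\|u\|_{2;10}.
\]

(ii) The kernel $k_t$ of $e^{-it\Lambda}P_K$ satisfies $\|k_t\|_\infty\lesssim K^{3/4}t^{-5/6}$ and $\|k_t\|_4\lesssim K^{7/8}t^{-1/2}\log t$.

The following hold for all $t\in\R$.

(iii) $\|e^{-it\Lambda}u\|_\infty\lesssim\langle t\rangle^{-5/6}\min\big(\|u\|_{1;15},\|\x^{0.35}u\|_{4/3;15}\big)$.

(iv) $\|\x^ae^{-it\Lambda}u\|_4\lesssim\langle t\rangle^{a-0.489}\|\x^{0.49}u\|_{2;15}$ for $0\le a\le0.36$.

(v) $\|\x^se^{it\Lambda}u\|_2\lesssim\|\x^su\|_2+\langle t\rangle^s\big(\|u\|_{H^1}+\|u\|_2^{1-s}\|u\|_{4/3}^s\big)$ for $0<s<1$.
\end{lemma}

\begin{proof}
(i) At points with $|x|\le t/10$ we only need the kernel on $|x|\le t/5$. There the phase is nonstationary, and the kernel is $O(K^{3/4}t^{-3/2})$. This suffices.

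Let $|x|=r\ge t/10$. On the angular harmonic $e^{in\theta}$, the operator has the radial kernel
\[
\int J_n(r\rho)J_n(r'\rho)e^{-it\lambda(\rho)}P(\rho)\rho\,d\rho .
\]
Stationary phase in the integral formula for the Bessel function gives $J_n(z)=\sum_\pm e^{\pm iz}a_\pm(z)$, with $|\partial_z^ja_\pm|\lesssim\langle n\rangle^{1+j}\langle z\rangle^{-1/2-j}$ for $j=0,1$. On the support of $P$ we have $|\lambda''|\gtrsim2^{-l}\lambda'(K)/K$. Van der Corput's lemma \cite[Chapter VIII]{St} bounds the kernel by
\[
C\langle n\rangle^3K(tK)^{-1/2}\langle r'K\rangle^{-1/2}\big(t2^{-l}\lambda'(K)/K\big)^{-1/2}\lesssim\langle n\rangle^3K^{3/4}2^{l/2}t^{-1}\langle r'\rangle^{-1/2}.
\]
On the last shell the same bound follows from the length of the support. Five rotations allow us to sum over $n$. The proof is unchanged if $P$ is multiplied by a smooth radial symbol or by $\xi_j/|\xi|$.

(ii) Apply the proof of (i) to a point mass. Each piece is bounded in $L^\infty$ by $K^{3/4}2^{l/2}t^{-1}$, and in $L^2$ by $K2^{-l/2}$. Sum over $l$, interpolating first for the $L^4$ bound.

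In (iii) and (iv), Bernstein's inequality handles $|t|\le2$, and we may assume $t\ge2$. Derivatives of $u$ give the summation over large $K$.

(iii) The first bound follows from (ii). For the second, split $u$ smoothly at $|x|\approx t/20$. For the inner part use (i) and $\x^{-0.85}\in L^4$. For the outer part use the $L^4$ bound in (ii), which gives $t^{-0.85}\log t$.

(iv) Let $u$ be supported in $|x|\le R$. By \eqref{sob}, $\|Pu\|_2\lesssim(R2^{-l})^{1/2}\|u\|_2$. Interpolate this with (i) if $R\le t/10$, and use Bernstein's inequality otherwise. We get
\[
\|e^{-it\Lambda}P_Ku\|_4\lesssim K^{3/8}\langle K\rangle^{1/8}\min\big(1,(R/t)^{1/2}\log t\big)\|u\|_{2;10}.
\]
Next, $xe^{-it\Lambda}P_Ku=e^{-it\Lambda}(P_K(xu)+m(D)u)$, where $m$ is a symbol at scale $K$ of size $K^{-1}+t\lambda'(K)$. By H\"older's inequality, the weight $\x^a$ therefore costs $(R+K^{-1}+t\lambda'(K))^a$. Apply this to $\varphi_Ru$ and sum over $R$ and $K$, using $a<3/8$.

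(v) Use the difference-quotient norm of $H^s$ for $e^{it\Lambda(\xi)}\hat u$, and the bound $|\Lambda(\xi+\eta)-\Lambda(\xi)|\lesssim|\eta|\lambda'(|\xi|)$ for $|\eta|\le1$. This gives $\|\x^su\|_2+\langle t\rangle^s\|\lambda'(|D|)^su\|_2$. Finally, $\||D|^{-1/2}u\|_2\lesssim\|u\|_{4/3}$.
\end{proof}

\section{Dispersive analysis, II: proof of Proposition \ref{Pdisp}}\label{s7}

\subsection{The quadratic increments}
\begin{lemma}\label{quad}
Let $T,I,\omega$ be as in \eqref{B4}, and let $\Delta=\int_Ie^{it\omega}e^{it\Lambda}\Q(V,V)\,dt$. Then
\begin{gather}
\|\Delta\|_{2;M}\lesssim\e_1^2T^{-0.497},\qquad\|(1-\chi_1(D))\Delta\|_{2;M}\lesssim\e_1^2T^{-2/3},\label{qa}\\
\sup_{s\in\R}\|e^{-is\Lambda}\Delta\|_{\infty;M}\lesssim\e_1^2T^{-0.9}.\label{qc}
\end{gather}
For $R\ge T^{1.01}$ we can write $\Delta=\Delta^{\rm in}+\int_Ie^{it\omega}e^{it\Lambda}u_R\,dt$. The function $\Delta^{\rm in}$ and its derivatives of order at most $M$ are $O_n(\e_1^2|x|^{-n})$ on $|x|\ge10R$, for every $n$, and
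\begin{equation}\label{qd}
\|u_R\|_{1;M}\lesssim\e_1^2T^{0.001}R^{-0.98},\qquad\|u_R\|_{2;M}\lesssim\e_1^2T^{0.001}R^{-1.48}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $T$ large. We distribute the $M$ derivatives over the two inputs, and omit them and the factor $\e_1^2$. In $\Q(V,V)$ all three frequencies lie in $[cT^{-\delta},CT^\delta]$, and the angular frequencies are $O(T^{2\delta})$.

Write $X\lessapprox Y$ for $X\lesssim T^{20\delta}Y=T^{0.01}Y$. This absorbs the following losses, together with all logarithms:
\begin{itemize}
\item $T^{3\delta/2}$ from the symbol;
\item $T^{6\delta}$ from Lemma \ref{schur};
\item $T^{5\delta}$ from the angle in Step 4;
\item $T^\delta$ from each use of Bernstein's inequality or of a supremum over a circle.
\end{itemize}
Apply Lemma \ref{split} to both inputs, with $\mu=T^{-\delta}$.

\textbf{Step 1: an input $f^{\rm hi}$.} This input is $\lessapprox T^{-0.96}$ in $L^2$. The other input is $V$, or $V$ minus its high part. It is $\lessapprox T^{-0.8}$ in $L^\infty$ and $\lessapprox T^{-0.48}$ in $L^4$. The contribution to $\Delta$ is thus $\lessapprox T^{-0.76}$ in $L^2$.

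For \eqref{qc}, estimate the product in $L^{4/3}$. By Lemma \ref{lin}(ii), $\int_I\|k_{s-t}\|_4dt\lessapprox T^{1/2}$. This gives $\lessapprox T^{1/2-0.96-0.48}=T^{-0.94}$.

By Minkowski's inequality it remains to consider
\begin{equation}\label{free}
\hat\Delta(\xi)=\int_I\int e^{it(\Phi+\omega)}m(\xi,\eta)\hat g_1(\xi-\eta)\hat g_2(\eta)\,d\eta\,dt,\qquad|\omega|\le3\mu,
\end{equation}
with $g_1,g_2$ independent of time. Each $g_i$ is either \emph{near}, coming from $f^\flat$, or \emph{small}, with $\|g_i\|_2\lesssim T^{-0.48}$. For a near input, \eqref{sob} gives $\|\hat g_i\|_\infty\lessapprox T^{0.01}$. From now on we prove \eqref{qc} by bounding $\|\hat\Delta\|_1$.

\textbf{Step 2: the nonresonant part.} Insert $1-\chi((\Phi+\omega)/\mu)$ in \eqref{free} and integrate in $t$. This leaves two boundary terms, with the multiplier
\[
\frac{1-\chi((\Phi+\omega)/\mu)}{\Phi+\omega}=\int e^{is(\Phi+\omega)}k(s)\,ds,\qquad|k(s)|\lesssim_n\langle\mu s\rangle^{-n}.
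\]
At times comparable to $T$, both free waves are $O(T^{\delta-0.48})$ in $L^4$. For a small input this is Bernstein's inequality. For a near input it is Lemma \ref{lin}(iv), where the extra derivatives cost $T^{16\delta}$. So this part is $\lessapprox T^{-0.96}$ in $L^2$, and its Fourier transform obeys the same bound in $L^1$.

In the remaining part the time integral is bounded by
\[
C\min(T,|\Phi+\omega|^{-1})1_{\{|\Phi+\omega|\le2\mu\}}\lesssim\sum_{1/T\le\epsilon\le4\mu}\epsilon^{-1}1_{\{|\Phi+\omega|\le\epsilon\}},
\]
with $\epsilon$ dyadic. Since $\mu\ll\Kl^{1/2}$, Lemma \ref{schur} applies.

\textbf{Step 3: two small inputs.} Lemma \ref{schur}(a) gives $\|\Delta\|_2\lessapprox T^{1/4-0.96}=T^{-0.71}$. Lemma \ref{schur}(c), applied in the two input variables, gives $\|\hat\Delta\|_1\lessapprox T^{-0.96}$.

\textbf{Step 4: one near and one small input.} Suppose that $g_1$ is near. Let $\theta$ be the angle between $\xi$ and $\eta$, and put $\vartheta=T^{-1/2+3\delta}$. We claim that the region $|\sin\theta|\ge\vartheta$ can be smoothly removed, with an error $O(T^{-10})$. This holds whether $g_2$ is small or near.

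To see this, fix $t,\xi,|\eta|$, and use $\varrho=|\xi-\eta|$ as the variable in place of $\theta$. The phase is $\pm t\lambda(\varrho)$ plus a constant, so its derivative is at least $0.9T$. A radial derivative of $\hat g_1$ costs $T^{0.98}$.

By the law of cosines, the cosines of the angles that $\eta$ and $\xi-\eta$ make with $\xi$ have $\varrho$-derivatives $O(\Kh)$. Their sines are $\gtrsim\vartheta\Kh^{-2}$. So each derivative of the angles, the Jacobian, the symbol or the cutoffs costs at most $C\Kh^5\vartheta^{-2}\lesssim T^{1-\delta}$. The angular frequencies contribute at most $T^{2\delta}\Kh^3\vartheta^{-1}$, which is smaller. Repeated integration by parts proves the claim.

On what remains, all three angles of the frequency triangle have sine $O(T^{2\delta}\vartheta)$. If $g_2$ is small, the two bounds in Lemma \ref{schur}(d) give
\[
\|\Delta\|_2\lessapprox T^{0.01-1/4-0.48}=T^{-0.72},\qquad\|\hat\Delta\|_1\lessapprox T^{0.01-1/2-0.48}=T^{-0.97}.
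\]

\textbf{Step 5: two near inputs.} Derivatives of both $\hat g_i$ now cost $T^{0.98}$. Integration by parts in $\eta$ removes the region $|\nabla_\eta\Phi|\ge T^{-0.01}$.

Elsewhere the sines of the angles are $O(T^{2\delta-0.01})\ll\Kh^{-1}$, and $|\nabla_\eta\Phi|\ll\Kh^{-3/2}$. By Lemma \ref{geo}(ii), $(\xi,\eta)$ lies in the neighborhood $\mathcal O$ of the space-time resonances. There $\chi_1(\xi)=1$, so this term does not enter the second bound in \eqref{qa}.

Only the functions $f_R'$ contribute at these input frequencies. By \eqref{sob}, any partial sum of them has Fourier transform $O(T^\delta)$. We localize the angle as in Step 4. All frequencies are now comparable to $1$, and Lemma \ref{schur}(d) gives
\[
\|\Delta\|_2\lesssim T^{2\delta}\vartheta\log^2T\lesssim T^{-0.497}.
\]

To bound $\|\hat\Delta\|_1$, group the $f'_R$ with $R\le T^{1/2}$ into one piece of scale $T^{1/2}$, and keep the others separate. Consider a pair of pieces. By symmetry we may assume that $g_2$ has the larger scale $R$. Put $v=T^\delta R/T$.

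In $\mathcal O$ we have $|\nabla_\eta\Phi|\approx|\eta-\xi/2|$. Integration by parts in $\eta$ therefore restricts us to $||\eta|-|\xi|/2|\le2v$. This cutoff does not depend on $\theta$, so the angle can again be localized. On the resulting set,
\[
\Phi+\omega=\psi(|\eta|)+O(v),\qquad\psi(\rho)=\pm(\lambda(2\rho)-2\lambda(\rho))+\omega,
\]
where $|\psi'|\approx1$ and $|\partial_{|\xi|}\Phi|\approx1$. Integrating first in $\xi$, we obtain
\[
\|\hat\Delta\|_1\lessapprox T^{-1/2}\int_{|\eta|\approx1}|\hat g_2(\eta)|\min\big(1,v/|\psi(|\eta|)|\big)\,d\eta .
\]
For $R>T^{1/2}$ the integral is $O(R^{-1/2}v^{1/2})$, by Cauchy--Schwarz. For $R=T^{1/2}$ it is $O(T^\delta v\log T)$. In both cases $\|\hat\Delta\|_1\lesssim T^{-0.98}$. This completes the proof of \eqref{qa} and \eqref{qc}.

\textbf{Step 6: the tails.} Split the profile of each input as $\chi(|x|/R)f+(1-\chi(|x|/R))f$. Let $u_R$ be the interaction of the two outer parts.

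All group velocities are $O(T^{\delta/2})$, and the kernels of the multipliers live at scale $T^\delta$. By nonstationary phase, in time $2T$ a wave moves by much less than $R$, up to rapidly decaying tails. So any term with an inner input has the stated decay on $|x|\ge10R$.

For the same reason, the outer waves remain in $|x|\ge R/2$, up to such tails. By \eqref{B3} they are $O(R^{-0.49})$ in $L^2$. One of them carries at most $M/2$ derivatives, so by \eqref{sob} it is $O(R^{-0.99})$ in $L^\infty$. The symbol costs $T^{2\delta}=T^{0.001}$, and \eqref{qd} follows.
\end{proof}

\subsection{Closing the bootstrap}
The bound \eqref{B4} is improved by \eqref{qa} and \eqref{dec3}. For the other bounds write
\[
f(t)=f(0)+\int_0^te^{is\Lambda}\C(s)\,ds+\sum_{1\le T\le t}\Delta_T .
\]
Here $T$ is dyadic, and $\Delta_T$ is the increment in Lemma \ref{quad} with $I=[T,\min(2T,t)]$ and $\omega=0$. For $s\le1$ we include $\Q(V,V)$ in $\C$, which preserves \eqref{dec3}. The hypothesis on the data and H\"older's inequality give
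\[
\|\x^{0.52}f(0)\|_{2;M}+\|\x^{0.35}f(0)\|_{4/3;M}\lesssim\e_0 .
\]

\subsubsection{Weighted bounds}
By Lemma \ref{lin}(v) and \eqref{dec3}, $\|\x^{0.52}e^{is\Lambda}\C\|_{2;M}\lesssim\e_1^2\langle s\rangle^{-1.04}$, which is integrable.

By \eqref{qd}, if $R\ge T^{1.01}$, the $\|\cdot\|_{2;M}$ norm of $\Delta_T$ on $|x|\ge10R$ is $O(\e_1^2T^{1.001}R^{-1.48})$. The same holds for $(1-\chi_1(D))\Delta_T$. Splitting at $|x|\approx T^{1.014}$, respectively at $|x|\approx T^{1.1}$, and using \eqref{qa}, we get
\begin{align*}
\|\x^{0.49}\Delta_T\|_{2;M}&\lesssim\e_1^2\big(T^{0.49686-0.497}+T^{1.001-1.00386}\big),\\
\|\x^{0.52}(1-\chi_1(D))\Delta_T\|_{2;M}&\lesssim\e_1^2\big(T^{0.572-2/3}+T^{1.001-1.056}\big).
\end{align*}
All the exponents are negative. Summing over $T$ improves \eqref{B3}.

\subsubsection{Decay}
By \eqref{dec2}, the difference $\tilde U-U$ is bounded by $C\e_1^2$ in all the norms of \eqref{B2}. So it suffices to estimate $\tilde U=e^{-it\Lambda}f$. The $L^2$ and $L^4$ bounds follow from the improved \eqref{B3} and Lemma \ref{lin}(iv).

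We turn to the norm $\|\cdot\|_{\infty;M-15}$. By Lemma \ref{lin}(iii) and \eqref{dec3}, the contribution of $f(0)$ and $\C$ is at most a constant times
\[
\e_0\langle t\rangle^{-5/6}+\e_1^2\int_0^t\langle t-s\rangle^{-5/6}\langle s\rangle^{-1.09}ds\lesssim(\e_0+\e_1^2)\langle t\rangle^{-5/6}.
\]
If $t\le200T^{1.05}$, then \eqref{qc} bounds $e^{-it\Lambda}\Delta_T$ by $C\e_1^2t^{-5/6}T^{-0.025}$.

Otherwise, use the decomposition of Lemma \ref{quad} with $R=T^{1.05}$. By the $L^1$ bounds in \eqref{qd} and Lemma \ref{lin}(iii), $u_R$ contributes $O(\e_1^2t^{-5/6}T^{-0.028})$. By \eqref{qa} and \eqref{qd},
\[
\|\Delta^{\rm in}\|_{2;M}\lesssim\e_1^2T^{-0.497},\qquad\|(1-\chi_1(D))\Delta^{\rm in}\|_{2;M}\lesssim\e_1^2T^{-0.553}.
\]
Both functions live in $|x|\le20R\le t/10$, up to tails that are handled by Lemma \ref{lin}(iii). We apply Lemma \ref{lin}(i), noting that $\chi_1$ vanishes near $\gamma_0$. It bounds $e^{-it\Lambda}\Delta^{\rm in}$ by
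\[
C\e_1^2R^{1/2}\big(t^{-1}T^{-0.497}+t^{-5/6}T^{-0.553}\big)\lesssim\e_1^2t^{-5/6}T^{-0.028}.
\]
Summing over $T$ improves \eqref{B2}. This proves Proposition \ref{Pdisp}. \qed

\section{Analysis of the phase functions}\label{s8}

Consider the triangle formed by $\xi$, $\zeta$ and $\xi-\zeta$, with side lengths in fixed dyadic ranges, and let $|\zeta|\approx K$. Let $\Phi=\pm\Lambda(\xi)\pm\Lambda(\zeta)\pm\Lambda(\xi-\zeta)$. For fixed $\xi$, let $(\rho,\theta)$ be polar coordinates for $\zeta$, with $\theta$ measured from $\xi$. Let $\Theta$ be the largest sine of an angle of the triangle.

Let $\mathcal O$ be a small fixed neighborhood of $\{|\xi|=\gamma_1,\ \zeta=\xi/2\}$ if $\pm\Phi=\Lambda(\xi)-\Lambda(\zeta)-\Lambda(\xi-\zeta)$. For other signs, $\mathcal O$ is empty. In $\mathcal O$, $\Phi$ has a definite Hessian in $\zeta$, its critical point is $\zeta=\xi/2$, and $|\partial_{|\xi|}\Phi|\approx1$. This is because $\gamma_1/2>\gamma_0$.

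\subsection{Resonant sets}
\begin{lemma}\label{geo}
There are constants $c_0,c>0$ with the following properties.

(i) If $\Kl\Kh\le c_0$, then $|\Phi|\gtrsim\Kl^{1/2}$, and $1/\Phi$ has size $\Kl^{-1/2}$.

(ii) Suppose that $|\Phi|\le c\Kl^{1/2}$ and $\Theta\le c$. Then $\Kl\Kh\approx1$. If $K\ll\Kh$, then $|\partial_\rho\Phi|\gtrsim\Kh^{1/2}$. If $\Theta\le c/\Kh$ and $(\xi,\zeta)\notin\mathcal O$, then $|\partial_\rho\Phi|\gtrsim\Kh^{-3/2}$.
\end{lemma}

\begin{proof}
We have $|\Phi|\gtrsim\Kl^{1/2}$ unless $\pm\Phi=\lambda(d)-\lambda(a)-\lambda(b)$, where the sides satisfy $a\le b<d\le a+b$. Assume this, with the plus sign. Put $p=ab$, $r=a+b$ and $\Psi=\lambda(r)-\lambda(a)-\lambda(b)$, so that $\Phi\le\Psi$. Squaring twice gives
\[
\Psi=\frac{p\,[(9p-4)r^2-4(1-p)^2]}{(\lambda(r)+\lambda(a)+\lambda(b))(3pr+2\lambda(a)\lambda(b))}.
\]
If $p\le0.4$, the denominator is comparable to $a^{1/2}b\langle b\rangle^2$, and $-\Psi\gtrsim a^{1/2}$. If $p\ge1$, the bracket is comparable to $pr^2$ because $r^2\ge4p$, and $\Psi\approx ab^{1/2}$. Also, $a=b$ and $\Psi=0$ force $a=\gamma_1/2$.

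The case $p\le0.4$ gives the lower bound in (i). For the symbol bound, suppose first that $\Kl\ll\Kh$ and the two large frequencies have the same sign in $\Phi$. Then $\Phi$ has size $\lambda(\Kh)\approx|\Phi|$. In all other cases it has size $\lambda(\Kl)+\Kl\lambda'(\Kh)\lesssim\Kl^{1/2}$. This proves (i).

For (ii), $r-d=O(a\Theta^2)$, so $\Phi=\Psi+O(a\lambda'(b)\Theta^2)$. Hence $0.4\le ab\le1$. We claim that
\begin{equation}\label{vel}
\lambda'(y)-\lambda'(x)\gtrsim(y-x)y^{-1/2}\qquad\text{if }x<y\text{ and }xy\ge0.4 .
\end{equation}
If $x\ge0.4>\gamma_0$, integrate $\lambda''$. If $x<0.4$, use $\lambda'(x)^2=(1+3x^2)^2/(4x(1+x^2))$. It gives $\lambda'(x)^2\le1.89/(4x)\le1.2y$ and $\lambda'(y)^2\ge1.5y$, which proves \eqref{vel}.

Since the triangle is nearly flat,
\[
|\partial_\rho\Phi|=\big|\lambda'(\rho)-\lambda'(|\xi-\zeta|)\big|+O(\Kh^{1/2}\Theta^2).
\]
By \eqref{vel}, the main term is $\gtrsim b^{1/2}$ for the pair of sides $(a,d)$. It is $\gtrsim b^{-3/2}$ for $(b,d)$, and $\gtrsim(b-a)b^{-1/2}$ for $(a,b)$. In the last case, if $b-a$ is small then $a$ and $b$ are close to $\gamma_1/2$, and $(\xi,\zeta)\in\mathcal O$. This proves (ii).
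\end{proof}

\subsection{Bounds on sublevel sets}
Let $T\ge2$, $1/T\le\epsilon\le1$ and $|\omega|+\epsilon\le c\Kl^{1/2}$. Let $\Sigma$ be the set of $(\xi,\zeta)$ in the given dyadic ranges with $|\Phi+\omega|\le\epsilon$. By Lemma \ref{geo}(i) we may assume $\Kl\Kh\gtrsim1$. For radial $F\ge0$, let $S(F)$ be the $L^2$ norm of the operator
\[
u\mapsto\epsilon^{-1}\int1_\Sigma(\xi,\zeta)F(|\zeta|)u(\xi-\zeta)\,d\zeta .
\]

\begin{lemma}\label{schur}
(a) $S(F)\lesssim T^{1/4}\langle K\rangle^6\Kh^{-1/2}\|F\|_{L^2(\R^2)}$.

(b) Let $F$ be supported within $1/5$ of $\gamma_0$ or $\gamma_1$. Then $S(F)\lesssim\Kh^{-1/2}\|F\|_1$ for large $\Kh$, and $S(F)\lesssim(\|F\|_1\|F\|_\infty)^{1/2}$ for bounded $\Kh$.

(c) $S(1)\lesssim\Kh^6$.

(d) Let $\Sigma'=\Sigma\cap\{\Theta\le\vartheta\}$, where $\vartheta\le c/\Kh$. With $\Sigma'$ in place of $\Sigma$, we have $S(1)\lesssim\Kh^6\vartheta T^{1/4}$. The function $\xi\mapsto\epsilon^{-1}|\{\zeta:(\xi,\zeta)\in\Sigma'\}|$ has $L^2$ norm $O(\Kh^6\vartheta\log T)$.
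\end{lemma}

\begin{proof}
We use Schur's test. Its two integrals have the same form, so we fix $\xi$ and estimate $\epsilon^{-1}\int1_\Sigma F\rho\,d\rho\,d\theta$.

For fixed $\rho$, $\Phi$ is monotone in $\cos\theta$. Its derivative has size $\nu\approx\lambda'(|\xi-\zeta|)|\xi|\rho/|\xi-\zeta|\gtrsim\Kh^{-1}$. So the slices of $\Sigma$ with $\rho$ fixed satisfy
\begin{equation}\label{slice}
|\Sigma_\rho|\lesssim(\epsilon/\nu)^{1/2},\qquad|\Sigma_\rho\cap\{|\sin\theta|\ge\vartheta\}|\lesssim\epsilon/(\vartheta\nu).
\end{equation}
For fixed $\theta$, $\Phi$ is a semialgebraic function of $\rho$ of bounded complexity, so it has boundedly many intervals of monotonicity. Hence the part of the slice $\Sigma_\theta$ on which $|\partial_\rho\Phi|\ge D$ has length $O(\epsilon/D)$.

We first show that $\Sigma$ has measure $O(\epsilon\Kh^5)$ in $d\rho\,d\theta$. Where $\Theta\ge c/\Kh$ we have $|\sin\theta|\gtrsim\Kh^{-3}$, and \eqref{slice} applies. Where $\Theta\le c/\Kh$, outside $\mathcal O$, Lemma \ref{geo}(ii) applies. In $\mathcal O$ the measure is $O(\epsilon)$, by the Morse lemma. This proves (c). Together with Cauchy--Schwarz and the first bound in \eqref{slice}, it proves (a) when $K\approx\Kh$.

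If $K\ll\Kh$, then $\nu\approx K\Kh^{1/2}$ and $\Theta\approx|\sin\theta|$. By \eqref{slice}, the region $\Theta\ge c$ contributes
\[
\Kh^{-1/2}\|F\|_{L^1(d\rho)}\lesssim\Kh^{-1/2}\|F\|_{L^2(\R^2)}.
\]
The region $\Theta\le c$ is empty unless $K\Kh\approx1$, and then it has measure $O(\epsilon\Kh^{-1/2})$. By Cauchy--Schwarz it contributes
\[
\epsilon^{-1}K\|F\|_{L^2(d\rho)}(\epsilon\Kh^{1/2})^{1/4}(\epsilon\Kh^{-1/2})^{1/2}\lesssim T^{1/4}\Kh^{-1/2}\|F\|_{L^2(\R^2)}.
\]
This completes (a), and proves (b) for large $\Kh$.

For bounded $\Kh$ in (b), the support of $F$ avoids $\mathcal O$. Splitting at $|\sin\theta|=\vartheta\ll1$ gives $S(F)\lesssim\|F\|_1/\vartheta+\vartheta\|F\|_\infty$. Optimize in $\vartheta$.

For (d), the integral outside $\mathcal O$ is $O(\Kh^{5/2}\vartheta)$, by Lemma \ref{geo}(ii). In $\mathcal O$, for fixed $\theta$, the function $\Phi+\omega$ is uniformly convex or concave in $\rho$. Its critical value $z$ satisfies $|\partial_{|\xi|}z|\approx1$, and
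\[
\epsilon^{-1}|\Sigma_\theta|\lesssim(\epsilon+|z|)^{-1/2}.
\]
This is $O(T^{1/2})$ in $L^\infty_\xi$ and $O(\log T)$ in $L^2_\xi$. Integrating over $|\sin\theta|\le\vartheta$ gives the second claim.

For the first claim, split the kernel according to whether $|\xi|\ge|\xi-\zeta|$. In $\mathcal O$ the fixed frequency is the longest side. So for each half, only one of the two Schur integrals meets $\mathcal O$, and the loss is $(T^{1/2})^{1/2}$.
\end{proof}

\appendix

\section{The expansion of the Hamiltonian}\label{appA}

We prove Lemma \ref{multi}. On $\R^3_-=\{z<0\}$ let $\eta=e^{z|D|}h$ and $\Psi_0=e^{z|D|}\phi$. Under the map $(x,z)\mapsto(x,z+\eta)$, the Dirichlet integral over the fluid becomes
\[
\int_{\R^3_-}(1+\eta_z)|\nabla_x\Psi|^2-2\Psi_z\nabla_x\eta\cdot\nabla_x\Psi+\frac{1+|\nabla_x\eta|^2}{1+\eta_z}\Psi_z^2=:\int_{\R^3_-}(I+\mathbf A)\nabla\Psi\cdot\nabla\Psi .
\]
The symmetric matrix $\mathbf A$ is an analytic function of $\nabla\eta$ which vanishes at $0$.

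Let $\mathbb P$ be the orthogonal projection of $L^2(\R^3_-)^3$ onto the gradients of functions vanishing at $z=0$. The minimizer with trace $\phi$ satisfies $\mathbb P(I+\mathbf A)\nabla\Psi=0$. Since $\mathbb P\nabla\Psi_0=0$, this gives $\nabla\Psi=(I+\mathbb P\mathbf A)^{-1}\nabla\Psi_0$. Therefore
\[
\int\phi\,G(h)\phi=\int\phi|D|\phi+\sum_{m\ge0}(-1)^m\int_{\R^3_-}\nabla\Psi_0\cdot\mathbf A(\mathbb P\mathbf A)^m\nabla\Psi_0 .
\]
Integrating the cubic term by parts gives the formula for $H_3$ in Section \ref{s2}. The kinetic part of $H_k$ is a sum of at most $C^k$ chains
\[
\int\nabla\Psi_0\cdot\mathbf A_1\mathbb P\mathbf A_2\cdots\mathbb P\mathbf A_m\nabla\Psi_0,
\]
where each $\mathbf A_j$ is a monomial in $\nabla\eta$ and the coefficients are at most $C^k$. The surface part consists of integrals of monomials in $\nabla h=\nabla\langle D\rangle^{-1}\Re U$. It is estimated directly by H\"older's inequality.

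After reflection, $\mathbb P$ is a matrix of products of Riesz transforms. So it is bounded in $\|\x^a\cdot\|_p$ for $-2/p<a<2/p'$. It is also bounded on the algebra $W^{1,q}(\R^3_-)\subset L^\infty$. Indeed, it commutes with $\nabla_x$, and $\mathbb PF=\nabla\psi$ implies $\psi_{zz}=\mathrm{div}\,F-\Delta_x\psi$.

Mark at least two arguments of a chain, and assign to them exponents $1<p_i<\infty$ and weights $a_i$ such that
\[
\sum1/p_i=1,\qquad\sum a_i=0,\qquad a_i>-2/p_i .
\]
We claim that the chain is bounded by $C^k$ times the product of the norms $\|\x^{a_i}\cdot\|_{p_i}$ of the marked factors and the $W^{1,q}$ norms of the others.

The two ends of the chain that contain no marked factor are estimated in $W^{1,q}$, using $\mathbb P^*=\mathbb P$. Between them, each $\mathbb P$ acts on a function that contains a nonempty proper subset of the marked factors. Its exponent $p$ and weight $a$ are obtained by summing $1/p_i$ and $a_i$ over this subset. Thus $a>-2/p$, and the complementary subset shows that $a<2/p'$. This proves the claim.

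It remains to estimate the harmonic extensions. Plancherel's theorem gives $\|\nabla\eta\|_2+\|\nabla\Psi_0\|_2\lesssim\|U\|_2$. The kernel bound $|\nabla e^{z|D|}P_Ku|\lesssim K\langle Kz\rangle^{-2}\mathcal MP_Ku$ shows that, for $U$ at frequency $K$,
\begin{equation}\label{ext}
\|\x^a\nabla\eta\|_{L^p(\R^3_-)}+\|\x^a\nabla\Psi_0\|_{L^p(\R^3_-)}\lesssim K^{1/2-1/p}\|\x^aU\|_p .
\end{equation}
For $p\ge4$ we can sum over $K$, at the cost of one derivative. In the same way, the $W^{1,q}$ norms are $O(\|U\|_{W^{2,q}})$. Marking two arguments with $(p_i,a_i)=(2,0)$ proves (i).

For (ii), test $P_K\N_k$ against a function $V$. The last argument of $H_{k+1}$ is then $i\Lambda P_KV$. For the three estimates, use the following markings, in which the last entry belongs to $V$:
\[
(q,0),(q',0);\qquad(4,a),(4,a),(2,-2a);\qquad(4,a),(4,0),(4,0),(4,-a).
\]
By \eqref{ext}, the last argument costs at most $\min(K,1)^{1/q}\langle K\rangle^2$. This is summable for $K\le1$. For $K>1$ we first apply three derivatives to $\N_k$ and use the Leibniz rule. \qed

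\section{Removing the truncation}\label{appB}

\subsection{Existence}
On bounded time intervals, the truncated solutions are bounded in $H^{N_0}$ and Lipschitz in time with values in $L^2$. They are tight in $W^{10,4}$, by \eqref{dec1}. So a subsequence converges in $C_{\rm loc}([0,\infty);W^{8,4})$. By Lemma \ref{multi}(ii), the limit $U$ solves \eqref{eq} with data $U_0$. It inherits the bounds of Theorem \ref{main} and of Lemma \ref{timeder}.

\subsection{Uniqueness}
Let $U,U'$ be two solutions that are small in $H^{10}$, and put $w=U-U'$. Then $\partial_tw=-i\Lambda\mathbf Hw$, where $\mathbf H=\int_0^1H''(U'+\theta w)\,d\theta$. By Lemma \ref{multi}(i), $\mathbf H$ is symmetric, close to the identity on $L^2$, and Lipschitz in time. Hence
\[
\frac d{dt}\langle\mathbf Hw,w\rangle=\langle(\partial_t\mathbf H)w,w\rangle\lesssim\langle\mathbf Hw,w\rangle .
\]
By \eqref{B2}, our solution stays small in $H^{10}$. So the set of times at which another solution in $C([0,\infty);H^{N_0})$ agrees with it is both open and closed.

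\subsection{Continuity in $H^{N_0}$}
We use Friedrichs' mollification argument. Let $n=2N_0/3$, $Z=\partial_t^n$ and $W=ZU\in L^\infty_{\rm loc}L^2$. Then $\partial_tW=-i\Lambda(H''W+F_Z)$. As in Section \ref{s4}, $H''$ and $F_Z$ are locally Lipschitz in time, with values in $\mathcal L(L^2)$ and $L^2$ respectively.

Let $W_\epsilon$ be a forward mollification of $W$ in time. Then $\partial_tW_\epsilon=-i\Lambda(H''W_\epsilon+F_\epsilon)$, where $F_\epsilon\to F_Z$ locally uniformly and $\partial_tF_\epsilon$ is locally bounded in $L^2$, uniformly in $\epsilon$.

The identity \eqref{id} holds for the pair $W_\epsilon-W_{\epsilon'}$, $F_\epsilon-F_{\epsilon'}$. Since $W_\epsilon-W_{\epsilon'}\to0$ in $L^2_{\rm loc}L^2$, this energy and its derivative both tend to $0$ in $L^1_{\rm loc}$. So $W_\epsilon$ converges locally uniformly, and $W\in C([0,\infty);L^2)$.

Finally, $(-i\Lambda)^nU=W-D_Z$, and $U$ is continuous in $H^s$ for every $s<N_0$. The induction in Lemma \ref{timeder}, applied to differences, gives
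\[
\|D_Z(t)-D_Z(t')\|_2\lesssim\e_1\|U(t)-U(t')\|_{H^{N_0}}+o(1)\qquad\text{as }t'\to t.
\]
The first term on the right can be absorbed, so $U\in C([0,\infty);H^{N_0})$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
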